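\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\setlist[enumerate,1]{wide,label=\textbf{\upshape(\roman*)},labelindent=0pt,itemsep=.05in}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\ca}{\mathcal A}
\newcommand{\ck}{\mathcal K}
\newcommand{\cl}{\mathcal L}
\newcommand{\cz}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\ud}{\mathrm d}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
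\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Spontaneous stochasticity of directed polymers]{Spontaneous stochasticity of $d$-dimensional\\ directed polymers in a Gaussian environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero-temperature limit of the continuous directed polymer in $\R^d$
whose environment is white in time with Riesz covariance $|x|^{-\gamma}$. This is
also the vanishing viscosity limit of the KPZ equation. For every $d\ge1$ and every
$\gamma\in(0,2\wedge d)$, we prove that the free energy has no limit in probability,
whatever constants are subtracted. Whenever the centered free energies are tight,
each subsequential limit is a continuous directed metric that is correlated with the
environment but is not a function of it. Given the environment, the limiting path
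has atomless marginals at almost every time. At fixed temperature, resampling the
noise below one fixed length scale then changes the free energy by an amount
comparable to its standard deviation. We verify tightness for small $\gamma$ in
every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies a continuous directed polymer whose rough Gaussian environment is
kept fixed while the temperature goes to zero. One would expect the polymer to settle
on a ground state selected by the environment. We show that this picture fails in
every dimension: either the fluctuations blow up, or the limit has a randomness of
its own. Section~\ref{S:background} reviews earlier work,
Sections~\ref{S:she}--\ref{S:polymer} define the model, and Section~\ref{S:results}
describes the results and their proofs.

\subsection{Background}\label{S:background}

\subsubsection{Polymers in correlated environments}
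Chen, Ouyang, Tindel and Xia~\cite{COTX} constructed the polymer in $\R^d$ for all
covariances satisfying Dalang's condition, extending~\cite{AKQ}. They leave open its
large-time behavior outside the high-temperature regime. Their basic scale-invariant
example is the Riesz kernel $|x|^{-\gamma}$, for which large time and low temperature
are the same problem. The following works are closest to ours.

\begin{enumerate}
\item Medina, Hwa, Kardar and Zhang~\cite{MHKZ} predicted that, for slowly decaying
correlations ($\gamma<1/2$ when $d=1$), the fluctuation and wandering exponents are
\begin{equation}\label{E:flory}
 \chi=\frac{2-\gamma}{4+\gamma},\qquad \xi=\frac3{4+\gamma};
\end{equation}
see also~\cite{JTF}. In their picture the long-range part of the noise drives the
fluctuations, and the short-range part is irrelevant.

\item For bounded covariances with this decay, Lacoin~\cite{Lac} proved that the
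polymer wanders at least $T^\xi$ and at most $T^{3/4+o(1)}$. The free energy is
studied further in~\cite{CRW}, and a high-dimensional limit in~\cite{BAK}.

\item For noise that is smooth in space, the zero-temperature limit exists and is a
function of the noise~\cite{GIKP,BL}.
\end{enumerate}

\subsubsection{Spontaneous stochasticity}
A system is called spontaneously stochastic if it remains random, given its data and
forcing, after the regularization is removed. This is understood for particles carried
by rough flows~\cite{BGK,LJR} and for backward characteristics of the Burgers
equation~\cite{ED}. For the solution of a nonlinear equation itself it has been
observed in models of turbulence~\cite{BMEG} and proved in specially designed
systems~\cite{MR}.

Random metrics provide two extreme cases. The Liouville quantum gravity metric is a
function of the field that defines it~\cite{GM}. The directed landscape is a black
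noise in the sense of~\cite{Tsi}, and so retains nothing of the white noise that
produces it~\cite{HP}; see~\cite{GGH} for temperature chaos in that setting. The
limits found here lie strictly between these cases.

\subsection{The stochastic heat equation}\label{S:she}
Fix $d\ge1$ and $0<\gamma<2\wedge d$, and let $\chi,\xi$ be given
by~\eqref{E:flory}. Let $\dot W$ be a centered Gaussian noise with
\[
 \E[\dot W(t,x)\dot W(s,y)]=\delta(t-s)\,|x-y|^{-\gamma}.
\]
For a temperature $\nu>0$, let $\cz^\nu(s,x;t,\cdot)$ be the It\^o solution of
\[
 \partial_tZ=\tfrac\nu2\Delta Z+\nu^{-1}Z\dot W,\qquad Z(s,\cdot)=\delta_x .
\]
Up to a time change, this is the field of~\cite{COTX} with $\beta=\nu^{-3/2}$. The
function $h^\nu(t,y)=\nu\log\int\cz^\nu(0,x;t,y)\,\ud x$ is the Cole--Hopf solution,
with flat initial data, of
\[
 \partial_th=\tfrac\nu2\Delta h+\tfrac12|\nabla h|^2+\dot W .
\]
Writing $p_t$ for the heat kernel, we set
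\[
 \Phi^\nu(s,x;t,y)=\nu\log\frac{\cz^\nu(s,x;t,y)}{p_{\nu(t-s)}(y-x)},
\]
and we omit $\nu$ when $\nu=1$. Since $2\xi-1=\chi$ and $1-\gamma\xi=2\chi$, we have
\begin{equation}\label{E:scaling}
 \Phi^\nu(s,x;t,y)\overset{(d)}=T^{-\chi}\Phi(Ts,T^\xi x;Tt,T^\xi y),
 \qquad \nu=T^{-\chi},
\end{equation}
as random fields and jointly with the correspondingly rescaled noise.

\subsection{The polymer measure}\label{S:polymer}
The polymer from $(s,x)$ to $(t,y)$ is the Markov path $X$ whose finite-dimensional
densities are proportional to products of the kernels $\cz^\nu$. Integrating over $y$
gives the polymer with a free end, whose partition function we denote by
$\cz^\nu(s,x;t,*)$. We write $\langle\cdot\rangle$ for the quenched expectation. When
$X$ is a sample of the polymer, $\PP$ and $\E$ refer to the joint law of the noise
and the path.

\subsection{Main results and strategy}\label{S:results}
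By~\eqref{E:scaling}, the following condition is necessary for a zero-temperature
limit to exist.

\begin{condition}\label{C:tight}
For some constants $c_T$, the family
$\{T^{-\chi}(\Phi(0,0;T,0)-c_T);\,T\ge1\}$ is tight.
\end{condition}

Our main result is Theorem~\ref{T:main}. Together with Section~\ref{S:tight}, it
gives the following.

\begin{enumerate}
\item For every $d$ and $\gamma$, and for any constants $c_\nu$, the variable
$\Phi^\nu(0,0;1,0)-c_\nu$ does not converge in probability as $\nu\to0$.

\item Under Condition~\ref{C:tight}, the renormalized free energy is tight as a field
(Theorem~\ref{T:tight}). Every subsequential limit is correlated with $W$, and none is
a function of $W$. The height increments, and hence the Burgers velocity, are not
functions of $W$ either. Given $W$, the position of the limiting polymer at almost
every time has no atoms.

\item Under the same condition, at temperature one, the noise at length scales below a
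fixed constant accounts for a positive fraction of the variance of
$\log\cz(0,0;T,*)$ for all large $T$. So the short-range noise does not affect the
exponents, but it does affect the realization at leading order.

\item Condition~\ref{C:tight} holds in every dimension when $\gamma$ is small enough
(Theorem~\ref{T:small}). In that range (ii) and (iii) are unconditional.
\end{enumerate}

The mechanism is the inequality $\chi<1/2$. If the path were known, small-scale noise
would accumulate along it like $T^{1/2}$, which exceeds the total fluctuation
$T^\chi$. The path must therefore be hard to predict
(Proposition~\ref{P:amplify}). On the other hand, suppose that the large-scale noise
nearly determined the free energy over a long range of scales. We show that geodesics
with nearby endpoints merge, so the path could then be located with only
$\ep\log T$ additional bits (Proposition~\ref{P:predict}). These two facts are
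incompatible.

Several tools come from first passage percolation. Lemma~\ref{L:contact} is a local
modification argument in the tradition of~\cite{vdBK}, and coalescence was derived
from small perturbations of the weights in~\cite{DEP}. Theorem~\ref{T:small} uses the
averaging trick of~\cite{BKS}, applied to polymers in~\cite{AZ}. The idea of gaining a
constant factor in the variance at each scale is due to Basu, Sidoravicius and
Sly~\cite{BSS}.

We do not prove that the subsequential limits all have the same law. Our range of
$\gamma$ in (iv) is not explicit, and it presumably falls short of the range
predicted in~\cite{MHKZ}.

\subsection{Outline of the paper}
Section~\ref{S:prelim} decomposes the noise into scales and records properties of the
partition function. Section~\ref{S:tight} treats tightness, and Section~\ref{S:main}
proves spontaneous stochasticity. The appendices contain a lattice animal estimate and
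an inequality on product spaces.

\section{Preliminary results}\label{S:prelim}

We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$, and $\fl x\in\Z^d$ for the
coordinatewise integer part of $x$.

\subsection{Scale decomposition of the noise}
Fix a smooth radial function $\varphi\ge0$, supported in the ball of radius $1/2$ and
normalized so that
$\int_0^\infty\rho^{-1-\gamma}(\varphi*\varphi)(x/\rho)\,\ud\rho=|x|^{-\gamma}$.
We realize the noise as
\[
 \dot W(t,x)=\int_0^\infty\!\!\int_{\R^d}\rho^{-(1+d+\gamma)/2}
 \varphi\Big(\frac{x-z}\rho\Big)\eta(t,z,\rho)\,\ud z\,\ud\rho ,
\]
where $\eta$ is a white noise. Let $\ca_R$ be the $\sigma$-field generated by $\eta$
on $\{\rho>R\}$, and let $W^{>R}$ be the corresponding part of $W$. It is smooth in
space, with variance $CR^{-\gamma}$ per unit time. The remaining part has range of
dependence $R$. In~\eqref{E:scaling}, the scale $\rho$ corresponds to $T^\xi\rho$.

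\subsection{Some properties of the partition function}
As $R\downarrow0$, the Feynman--Kac integrals for $W^{>R}$ over any Borel set of
paths form a martingale, which is bounded in $L^2$ because $\gamma<2\wedge d$. The
limit is the unnormalized polymer measure of that set. The following standard
properties are inherited from the smooth case; see also~\cite[Section~2]{COTX}.

\begin{enumerate}[label=\textbf{(P\arabic*)}]
\item\label{P:ck} The kernels $\cz^\nu$ satisfy the Chapman--Kolmogorov equation and
are independent over disjoint time intervals. Their law is invariant under
translations and time reversal. The weight of a set of paths depends on the scales
$\rho\le R$ only through $\eta$ within distance $R$ of those paths.

\item\label{P:shear} For $b\in H^1$, the shear
$\eta^b(t,z,\rho)=\eta(t,z+b(t),\rho)$ preserves the law of $\eta$ and each $\ca_R$.
In particular $\Phi(s,\cdot;t,\cdot)$ is stationary on $\R^{2d}$. If $b(s)=b(t)=0$,
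then Girsanov's theorem gives, for the polymer from $(s,x)$ to $(t,y)$ at $\nu=1$,
\[
 \log\big\langle e^{\int\dot b\cdot\ud X}\big\rangle
 =\Phi(\eta^b)-\Phi(\eta)+\tfrac12\textstyle\int|\dot b|^2 .
\]

\item\label{P:shift} Adding to $\dot W$ a function $k$ that is smooth in space
multiplies the weight of a path by $\exp(\nu^{-1}\int k(r,X_r)\,\ud r)$. So, by
Jensen's inequality,
\begin{equation}\label{E:jensen}
 \Big\langle\int k(r,X_r)\,\ud r\Big\rangle_{W}\le\Phi^\nu(W+k)-\Phi^\nu(W)
 \le\Big\langle\int k(r,X_r)\,\ud r\Big\rangle_{W+k}.
\end{equation}
If $k$ is a smooth compactly supported function of space times the indicator of a time
interval, it is a Cameron--Martin direction.

\item\label{P:fkg} Partition functions are nondecreasing in $\eta$, since
$\varphi\ge0$. Nondecreasing functions of $\eta$ are nonnegatively
correlated~\cite{Pitt}, also when part of $\eta$ is frozen.
\end{enumerate}

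\begin{lemma}\label{L:local}
Let $\Phi_t^*=\sup_{|x|,|y|\le\sqrt t}|\Phi(0,x;t,y)|$. Then
$\sup_{t\le t_1}\E e^{\Phi_t^*}<\infty$ for every $t_1$, and
$\|\Phi_t^*\|_q\le C_qt^\chi$ for $t\le1$.
\end{lemma}

\begin{proof}
By diffusive scaling it suffices to study $u=e^{\Phi(0,\cdot;1,\cdot)}$ with the noise
multiplied by $\beta=t^{(2-\gamma)/4}$. The chaos expansion and hypercontractivity
show that $u-1$ is $O(\beta)$ in every $L^q$, and H\"older continuous in $L^q$ with
constant $O(\beta)$.

Negative moments follow by a known argument~\cite{MF}. The function $\log u$ is convex
in the noise. Second moment bounds show that, with probability bounded below,
$u\ge1/2$ and the Malliavin derivative of $\log u$ has bounded norm. Gaussian
isoperimetry then gives $\log u$ a Gaussian lower tail. Now apply Kolmogorov's
criterion to $u$ and $1/u$, and note that $(2-\gamma)/4\ge\chi$.
\end{proof}

\section{Tightness at low temperature}\label{S:tight}

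For a constant $\mathsf p$, define
\[
 \bar\cl^\nu(s,x;t,y)=\Phi^\nu(s,x;t,y)-\mathsf p\,\nu^{1-1/\chi}(t-s),
 \qquad \cl^\nu=\bar\cl^\nu-\frac{|y-x|^2}{2(t-s)},
\]
with $\bar\cl^\nu=0$ when $s=t$. For a time interval $I$ of length at most $20$ and
$z\in\R^d$, set
\[
 U(I,z)=1+\sup\frac{|\bar\cl^\nu(\mathsf u)-\bar\cl^\nu(\mathsf u')|}
 {|\mathsf u-\mathsf u'|^a\,(1+|x-z|+|y-z|)^{1/2}} .
\]
The supremum is over $\mathsf u=(s,x;t,y)$ and $\mathsf u'$ with times in $I$ and
$|\mathsf u-\mathsf u'|\le1$.

\begin{theorem}\label{T:tight}
Assume Condition~\ref{C:tight}. There are $\mathsf p\in\R$ and $a>0$ such that every
moment of $U(I,z)$ is bounded uniformly in $\nu\le1$, $I$ and $z$. Hence $\cl^\nu$ is
tight for locally uniform convergence. Every limit as $\nu\to0$ has independent
increments and satisfies
\[
 \cl(s,x;t,y)=\max_z\{\cl(s,x;r,z)+\cl(r,z;t,y)\},\qquad s<r<t .
\]
The polymer paths are tight as well, and their limits are geodesics of $\cl$.
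\end{theorem}

\begin{theorem}\label{T:small}
For every $d\ge1$ there is $\gamma_0>0$ such that Condition~\ref{C:tight} holds for
$0<\gamma<\gamma_0$.
\end{theorem}

\subsection{From tightness to moment bounds}
We take $\nu=1$. For a large constant $A\ge1$ and $t\ge1$, let
\[
 \sigma_t=At^\chi,\qquad w_t=(t\sigma_t)^{1/2},\qquad m_t=\E\Phi(0,0;t,0).
\]
\emph{In units of scale $t$} we measure time, space and free energy in multiples of
$t$, $w_t$ and $\sigma=\sigma_t$. The reference measure is then a Brownian bridge with
variance parameter $1/\sigma\le1$, whose expectation we denote by $\bE$. The
\emph{kernel} $Y(x,y)$ of a time interval is $\Phi$ minus its mean, in these units. If
an interval is cut at times $t_i$ into pieces with kernels $Y_i$, then
\begin{equation}\label{E:compose}
 Y(x,y)=\frac1\sigma\log\bE\exp\Big(\sigma\sum_iY_i(X_{t_{i-1}},X_{t_i})\Big)
 +\text{constant}.
\end{equation}
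We write $\ck$ for the energy $\frac12\int|\dot\pi|^2$ of the polygon $\pi$ through
the points $X_{t_i}$, minus that of the straight line. With $n$ pieces,
$\bE e^{\sigma\ck/2}\le2^{dn/2}$.

Let $S_t=\sup_{|x|,|y|\le1}|Y(x,y)|$ for the interval $[0,1]$ in units of scale $t$.
Our induction hypothesis is
\[
 \mathbf H(t):\qquad \E e^{S_r}\le10\quad\text{for all }1\le r\le t .
\]
For any fixed $t_1$, Lemma~\ref{L:local} and a union bound give
$\E e^{S_r}\le(CA^d)^{1/A}$ for $1\le r\le t_1$. So $\mathbf H(t_1)$ holds once $A$ is
large. In the next three lemmas, constants depend only on $d$ and on a positive lower
bound for $\chi$.

\begin{lemma}\label{L:equi}
Assume $\mathbf H(t/2)$ and $1/t\le\ep\le1/4$. In units of scale $t$, the kernel of
$[0,1]$ satisfies
\[
 \big\|\sup|Y(x,y)-Y(x',y')|\big\|_q\le C_q\,\ep^{\chi/2},
\]
where the points range over the unit ball with $|x-x'|,|y-y'|\le\ep$.
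\end{lemma}

\begin{proof}
Cut $[0,1]$ at $\ep$ and $1/2$. By stationarity and a union bound over boxes, a piece
of length $\ell$ satisfies
\begin{equation}\label{E:piece}
 |Y_i(x,y)|\le V\ell^{\chi/2}(1+|x|+|y|)^{\chi/2},
\end{equation}
where $V\ge1$ has bounded moments. Hence $|\sum_iY_i|\le\ck/8+CV^2$. Since
$\sigma\langle\ck\rangle/4\le\log\langle e^{\sigma\ck/4}\rangle$, the polymer from $x$
to $y$ has $\langle\ck\rangle\le CV^2$. In particular
$\langle|X_\ep-x|^2\rangle\le C\ep V^2$. Jensen's inequality now gives
\begin{align*}
 Y(x,y)-Y(x',y)&\le\Big\langle Y_1(x,X_\ep)-Y_1(x',X_\ep)
 +\frac{|X_\ep-x'|^2-|X_\ep-x|^2}{2\ep}\Big\rangle+C\ep\\
 &\le CV^2(\ep^{\chi/2}+\ep^{1/2}).
\end{align*}
Exchange $x$ and $x'$, and reverse time to treat the other endpoint.
\end{proof}

\begin{lemma}\label{L:upgrade}
There are $\ep_1>0$ and $t_1$ with the following property. Let $t\ge t_1$ and assume
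$\mathbf H(t/2)$. If $\PP(|Y(0,0)-c|>\ep_1)\le\ep_1$ for some constant $c$, in units of
scale $t$, then $\E e^{S_t}\le10$.
\end{lemma}

\begin{proof}
Let $S=\sup_{|x|,|y|\le1}|Y(x,y)-c|$. Lemma~\ref{L:equi} and a union bound over a grid
of mesh $\ep$ give
\[
 \PP(S>1/10)\le C\ep^{\chi/2}+C\ep^{-2d}\ep_1=:\kappa ,
\]
and $\kappa$ can be made as small as we like.

Next cut $[0,1]$ into a fixed number $n$ of equal pieces, where $n^\chi\ge4$. For a
small $c_n>0$, let $V_i=\sup_{x,y}\{|Y_i(x,y)|-c_n(|x|^2+|y|^2)\}$. These variables
are independent, and $\E e^{2V_i}\le C$ by $\mathbf H(t/2)$. By~\eqref{E:compose},
$Y$ is within $\sum_iV_i+C$ of a constant on the unit box. When $\kappa\le1/2$, that
constant is within $C$ of $c$. So $\E e^{2S}\le C$.

Since $Y$ is centered, $|c|\le\E S\le1/5$ for small $\kappa$. Therefore
$\E e^{S_t}\le e^{1/5}(e^{1/10}+C\sqrt\kappa)\le10$.
\end{proof}

\begin{lemma}\label{L:tube}
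Assume $\mathbf H(t)$, use units of scale $t$, and let $D\ge1$. With probability at
least $1-Ce^{-cD^2}$, every polymer on $[0,1]$ with endpoints in a given unit box of
$\R^{2d}$ has quenched probability at most $Ce^{-cD^2}$ of moving farther than $D$
from the straight line.
\end{lemma}

\begin{proof}
Let $a_{jk}$, $k<2^j$, be the Schauder coefficients of one coordinate of the bridge,
normalized to be standard Gaussian under $\bE$. Property~\ref{P:shear} gives,
uniformly over the box,
\[
 \langle\1\{\pm a_{jk}\ge\lambda\}\rangle\le\exp\big(-\lambda^2/2+\sigma(S+S')\big).
\]
Here $S$ and $S'$ are the suprema of $|Y|$ over the box for $\eta$ and for a shear of
$\eta$, so both have exponential tails. Take $\lambda=cD\sqrt\sigma\,2^{j/4}$ and sum
over $j$ and $k$. If no coefficient exceeds its threshold, the path stays within $D$
of the line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tight}]
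Choose $A$ so large that $\mathbf H(t_1)$ holds and, by Condition~\ref{C:tight}, the
probability bound in Lemma~\ref{L:upgrade} holds for all $t\ge1$. By induction,
$\mathbf H(t)$ holds for every $t$. From now on constants may depend on $A$. By
Lemma~\ref{L:local}, the bound~\eqref{E:piece} also holds for pieces shorter than one
original time unit.

Composing two pieces gives $|m_{s+t}-m_s-m_t|\le C(s+t)^\chi$. It follows that
$m_t=\mathsf pt+O(t^\chi)$ for some $\mathsf p$. The proof of Lemma~\ref{L:equi}
applies equally when the starting time is moved by $\ep^2$, which changes the energy
of the first piece by at most $C\ep V^2$ on average. Intervals that are too short for
this argument are covered by~\eqref{E:piece}, and distant endpoints are reduced to
close ones by a linear shear. We obtain, for some $a\in(0,1/8)$ and every $q$,
\[
 \|\bar\cl^\nu(\mathsf u)-\bar\cl^\nu(\mathsf u')\|_q
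 \le C_q\big((1+|x-y|)\,|\mathsf u-\mathsf u'|\big)^{2a}.
\]
Kolmogorov's criterion on unit cubes, summed over the cubes with $q$ large, bounds the
moments of $U$.

The bounds on Schauder coefficients in Lemma~\ref{L:tube} give tightness of the paths.
The composition law and the geodesic property follow from~\ref{P:ck} by Laplace's
principle, since the parabola dominates $\bar\cl^\nu$ at infinity.
\end{proof}

\subsection{Slowly decaying correlations}

\begin{proof}[Proof of Theorem~\ref{T:small}]
We choose integers $m$ and then $M$, both depending only on $d$. We then take $\gamma$
so small that $M^\chi\ge\sqrt M/2$ and $\xi\ge0.7$. Finally we take $A$ large, so that
$\mathbf H(t_1\vee M)$ holds. Assuming $\mathbf H(t/2)$ for some $t\ge t_1\vee M$, we
verify the hypothesis of Lemma~\ref{L:upgrade}. By induction this proves the theorem.

Work in units of scale $r=t/M$. The time interval consists of $M$ slabs with kernels
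$Y_i$. Let $F_x$ be the free energy from $(0,x)$ to $(M,x)$, and let $\bar F$ be its
average over $|x|\le M^{0.6}$. By Lemma~\ref{L:equi}, $(F_0-\bar F)/\sqrt M$ is small
in probability when $M$ is large. So it suffices to make $M^{-1}\Var\bar F$ smaller
than a given constant.

\step{Step 1: Total influence.}
Split $\eta$ into independent coordinates $B$ as follows. In each slab, the scales
$\rho>1$ form one coordinate, and the scales $\rho\le1$ are divided into \emph{cells}
indexed by the unit cubes of $\R^d$. A superscript $B$ means that $B$ is resampled.
Let $\Delta_B=\bar F-\E_B\bar F$, where $\E_B$ integrates over $B$. The Hoeffding
decomposition gives
\begin{equation}\label{E:hoeffding}
 \Var\bar F\le\frac1m\sum_B\|\Delta_B\|_2^2+\sum_B\|\Delta_B^{\le m}\|_2^2 ,
\end{equation}
where $\le m$ denotes the part of degree at most $m$.

By the Gaussian Poincar\'e inequality, each of the $M$ large-scale coordinates has
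$\|\Delta_B\|_2^2\le C_\gamma rw_r^{-\gamma}\sigma_r^{-2}\le C_\gamma A^{-2}$. They
are negligible when $A$ is large.

Now let $B$ be a cell of slab $i$. Consider a unit box of endpoints whose segments are
at distance $D$ from $B$. By~\ref{P:ck} and Lemma~\ref{L:tube},
\begin{equation}\label{E:cell}
 \big\|\sup\nolimits_{\rm box}|Y_i-Y_i^B|\big\|_q\le C_qe^{-c_qD^2}.
\end{equation}
For $j=1,2$, the sum of $\sup_{\rm box}|Y_i-Y_i^B|^j$ over the cells of the slab is
thus at most $(1+|z-z'|)\zeta_i(z,z')$. Here $(z,z')\in\Z^{2d}$ labels the box, and
$\zeta_i(z,z')$ has bounded moments. Jensen's inequality gives
$F_x-F_x^B\le\langle(Y_i-Y_i^B)(X_{i-1},X_i)\rangle$, and $\bar F-\bar F^B$ is
symmetric. Corollary~\ref{C:animal} therefore yields
\begin{equation}\label{E:influence}
 \sum_{\text{cells }B}\E|\bar F-\bar F^B|^j\le CM,\qquad j=1,2 .
\end{equation}
So the first term of~\eqref{E:hoeffding} is at most $CM/m$.

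\step{Step 2: A given cell is rarely important.}
Let $\tau=M^{0.01}$. Call a slab \emph{regular} if
$|Y_i(x,y)|\le\tau+M^{-10}(|x|^2+|y|^2)$ for all $x,y$. This fails with probability
smaller than any power of $M$. If all slabs are regular, paths with $\ck\ge10M\tau$
have quenched probability at most $e^{-\sigma M\tau}$. The other paths stay within
distance $M^2$ of the origin at integer times, and their steps are at most
$M^{0.51}/2$. Together with~\eqref{E:cell}, this shows that the cells at distance more
than $M^3$ from the origin contribute $o(M)$ to~\eqref{E:hoeffding}.

Let $B$ be one of the remaining cells, in slab $i$. Consider the event that
\begin{itemize}
\item all slabs are regular, before and after $B$ is resampled;
\item $|Y_i-Y_i^B|\le1/M$ for all endpoints of norm at most $M^2$ whose segment is at
distance at least $\tau$ from $B$.
\end{itemize}
Let $g_B$ be $\bar F-\bar F^B$ times the indicator of this event. Then
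$|g_B|\le C\tau$, and $\|\bar F-\bar F^B-g_B\|_2$ is smaller than any power of $M$.

Let $N_x(C')$ be the event that the polymer for $F_x$ lies within $M^{0.51}$ of $B$ at
time $i$ with quenched probability at least $e^{-C'\sigma\tau}$. On the event defining
$g_B$, we have $|F_x-F_x^B|\le2/M$ unless $N_x(C)$ occurs. Moreover, $N_x(C)$ implies
$N_x(C_m)$ after any $m$ slabs are replaced by other regular slabs. Replace by
independent copies the slabs that meet a given set $I$ of at most $m$ coordinates,
where the copy of $B$ counts as a coordinate. This gives
\begin{equation}\label{E:global}
 \E[g_B^2\mid I]\le C\tau^2\operatorname{avg}_{|x|\le M^{0.6}}\PP(N_x(C_m))+CM^{-2}.
\end{equation}

To bound the average, consider the polymer for $F_0$. Let $\mathcal N$ be the set of
centers of balls of radius $M^{0.51}$ that have quenched probability at least
$e^{-C_m\sigma\tau}$ at time $i$. Let $D$ be the width of $\mathcal N$ in the first
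coordinate. With $\lambda=M^{-1/2}$,
\[
 \lambda(D-2M^{0.51})-2C_m\tau\le\sigma^{-1}\log\Big(
 \big\langle e^{\sigma\lambda X_i^{(1)}}\big\rangle
 \big\langle e^{-\sigma\lambda X_i^{(1)}}\big\rangle\Big).
\]
By~\ref{P:shear}, the right side has mean at most $\lambda^2M=1$. Hence
$\E D\le C_mM^{0.51}$. By translation invariance, the average in~\eqref{E:global} is at
most $C\,\E D/M^{0.6}$. We conclude that $\E[g_B^2\mid I]\le C_mM^{-0.07}$.

\step{Step 3: Conclusion.}
Lemma~\ref{L:degree} and~\eqref{E:influence} give
\[
 \sum_B\|g_B^{\le m}\|_2^2\le C_mM^{-0.07/3}\,\tau^{1/3}\sum_B\E|g_B|
 \le C_mM^{0.98}.
\]
The variable $\Delta_B$ is obtained from $\bar F-\bar F^B$ by integrating over the copy
of $B$, an operation that commutes with truncation of the degree. Therefore
\[
 M^{-1}\Var\bar F\le C/m+o(1)+C_\gamma A^{-2},
\]
where $o(1)\to0$ as $M\to\infty$ with $m$ fixed. This is as small as required.
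\end{proof}

\section{Spontaneous stochasticity}\label{S:main}

\begin{theorem}\label{T:main}
Let $d\ge1$ and $0<\gamma<2\wedge d$.
\begin{enumerate}
\item There are no constants $c_\nu$ such that $\Phi^\nu(0,0;1,0)-c_\nu$ converges in
probability as $\nu\to0$.
\end{enumerate}
If Condition~\ref{C:tight} holds, there are also $c,R_0>0$ with the following
properties.
\begin{enumerate}[resume]
\item Let $F_T$ be $\log\cz(0,0;T,0)$ or $\log\cz(0,0;T,*)$. For $R\ge R_0$ and
$T\ge100R^{1/\xi}$,
\[
 \E\Var(F_T\mid\ca_R)\ge cT^{2\chi}\qquad\text{and}\qquad\Var F_T\le c^{-1}T^{2\chi}.
\]
\item Let $X^\nu$ be a polymer from $(0,0)$ to $(1,0)$, and let $(W,\cl,X)$ be any
subsequential limit in law of $(W,\cl^\nu,X^\nu)$ as $\nu\to0$. Then
$F=\cl(0,0;1,0)$ satisfies
\[
 \E\Var(F\mid W)\ge c\qquad\text{and}\qquad\Var\E[F\mid W]\ge c .
\]
The height $h(y)=\max_x\cl(0,x;1,y)$ satisfies $\E\Var(h(y)-h(0)\mid W)\ge c$ for
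$|y|\ge R_0$.
\item For almost every $s\in(0,1)$, the conditional law of $X_s$ given $W$ is almost
surely atomless.
\end{enumerate}
\end{theorem}

Until Section~\ref{S:proof} we assume Condition~\ref{C:tight}. We fix $N\ge100$ and
let $X$ be a polymer at temperature $\nu$ from $(0,0)$ to $(N,0)$. Constants do not
depend on $N$. The symbol $\Av$ denotes the average over the integers
$s\in[N/4,3N/4]$. All estimates remain valid on a shifted grid and on the larger
window $[N/8,7N/8]$. By scaling, they may also be applied \emph{at scale $u$}, for an
integer $1\le u\le N/100$. This means that time, space and free energy are measured in
multiples of $u$, $u^\xi$ and $u^\chi$.

\subsection{Local properties of the limiting polymer}\label{S:geometry}
In this subsection we let $\nu\to0$ along a subsequence. We choose it so that $W$,
$\cl^\nu$, $X$, and their analogues for the countably many modified noises used below,
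converge jointly in law. We keep the same notation for the limits and drop the index
$\nu$. The Cameron--Martin formula passes to the limit, because its density does not
depend on $\nu$. Set
\[
 F=\cl(0,0;N,0),\qquad G_s^-(z)=\cl(0,0;s,z),\qquad G_s^+(z)=\cl(s,z;N,0).
\]
The cost of passing through $(s,z)$ is $\Psi_s(z)=F-G_s^-(z)-G_s^+(z)\ge0$, and
$\Psi_s(X_s)=0$. We measure the local regularity along the path by
\[
 K_s=U([s-10,s+10],\fl{X_s})+|X_{s-10}-X_s|+|X_{s+10}-X_s| .
\]

\begin{lemma}\label{L:tame}
We have $\Av\E K_s^2\le C$. Let $\zeta(s,z)\ge0$ be a function of the noise in
$[s-10,s+10]$ and of an independent copy of that noise. Then, with $q=12d+6$,
\begin{equation}\label{E:transfer}
 \Av\E\,\zeta(s,\fl{X_s})\le C\sup_{s,z}\|\zeta(s,z)\|_q .
\end{equation}
Moreover, for $|r-s|\le3$ and $y\in\R^d$,
\begin{equation}\label{E:profile}
 |G_r^\pm(y)-G_s^\pm(X_s)|\le CK_s^2+|y-X_s|^2/10 .
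\end{equation}
These statements also hold for the polymer with a free end.
\end{lemma}

\begin{proof}
The first two claims follow from Corollary~\ref{C:animal}, applied to each arithmetic
progression of times with step $10$. We treat even and odd terms separately to obtain
independence. For~\eqref{E:profile}, the composition law gives
\[
 \cl(r,y;s+10,X_{s+10})+G^+_{s+10}(X_{s+10})\le G_r^+(y)
 \le G^+_{s-10}(X_{s-10})-\cl(s-10,X_{s-10};r,y).
\]
Both durations are at least $7$. Since $X$ is a geodesic,
$G^+_{s\pm10}(X_{s\pm10})=G_s^+(X_s)+O(K_s^2)$. The bound on $\bar\cl$ contained in
$K_s$ completes the estimate, and $G^-$ is treated symmetrically.
\end{proof}

In particular, a local event of probability at most $\pi$ occurs along the path with
average probability at most $C\pi^{1/q}$. We next show that almost optimal points are
close to the path.

\begin{lemma}\label{L:ties}
For $3\le w\le N^\xi$ and $\tau>0$,
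\[
 \Av\PP\big(\exists z:\ |z-X_s|\ge w,\ \Psi_s(z)\le\tau\big)
 \le C\big(\tau/w^{\chi/\xi}\big)^{1/4}.
\]
\end{lemma}

\begin{proof}
We first prove, for small $\theta$ and $K=\theta^{-1/4}$, that
\begin{equation}\label{E:ties}
 \Av\PP\big(\exists z:\ 3\le|z-X_s|\le K,\ \Psi_s(z)\le\theta\big)\le C\theta^{1/4}.
\end{equation}

\step{Step 1: A perturbation that preserves the law.}
Let $\ep=c/K^2$. Let $V(x)$ be $\ep^{-1/2}$ times the integral over $[s,s+\ep]$ of the
part of $\dot W(\cdot,x)$ with scales in $[1/2,1]$. This is a smooth stationary
Gaussian field with range one, whose law does not depend on $\ep$. Let $V'$ be an
independent copy, and put
\[
 \vartheta=\theta^{1/2},\qquad \Delta=(\cos\vartheta-1)V+(\sin\vartheta)V' .
\]
Adding $\ep^{-1/2}\1_{[s,s+\ep]}\Delta$ to $\dot W$ does not change its law. So the new
free energy $F'$ has the same mean as $F$.

Let $\mu_z$ be the limit of the normalized mean occupation measures on $[s,s+\ep]$ of
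the polymer from $(s,z)$ to $(N,0)$. By~\eqref{E:jensen},
\begin{equation}\label{E:gain}
 F'\ge F-\Psi_s(z)+\sqrt\ep\,\mu_z(\Delta).
\end{equation}
We use this only for $z=X_s$ and for a minimizer $z$ of $\Psi_s$ on the shell
in~\eqref{E:ties}. Neither point depends on $V'$. If $\Psi_s(z)\le1$,
then~\eqref{E:profile} shows that $\mu_z$ is supported within
$C(K_s+|z-X_s|)\sqrt\ep$ of $z$.

\step{Step 2: Comparing the means.}
Let $\zeta=\sup_x|V(x)|/(1+|x-\fl{X_s}|)^{1/2}$. Lemma~\ref{L:tame} gives
$\Av\E\zeta^2\le C$, and hence $\Av\E\mu_{X_s}(V)\le C$. Let $\mathcal E_s$ be the
event in~\eqref{E:ties} intersected with $\{K_s\le K,\ \zeta\le\sqrt K\}$. This removes
a set of average probability at most $C/K$. Take the larger of the two
bounds~\eqref{E:gain} and use $\E F'=\E F$. We get
\[
 \Av\E\Big[\1_{\mathcal E_s}\big(\sqrt\ep\,(\mu_z-\mu_{X_s})(\Delta)-\theta\big)_+\Big]
 \le-\sqrt\ep\Av\E\mu_{X_s}(\Delta)\le C\sqrt\ep\,\vartheta^2 .
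\]
On $\mathcal E_s$, each of the two measures is supported within $1/2$ of its starting
point. So $(\mu_z-\mu_{X_s})(V')$ is conditionally Gaussian with variance bounded
below, while $|(\mu_z-\mu_{X_s})(V)|\le CK$. Since $\vartheta K\to0$ and
$\theta\ll\sqrt\ep\,\vartheta$, the left side is at least
$c\sqrt\ep\,\vartheta\Av\PP(\mathcal E_s)$. This proves~\eqref{E:ties}.

\step{Step 3: Summing over scales.}
We may assume that $\tau/w^{\chi/\xi}$ is small. Apply~\eqref{E:ties} with
$\theta=\tau u^{-\chi}$ at the dyadic scales $u\le N/100$, starting from the largest
one with $3u^\xi\le w$. The bounds form a geometric series. The shells cover all
distances from $w$ to $c\,\theta_*^{-1/4}N^\xi$, where $\theta_*\le C\tau/w^{\chi/\xi}$
is the last value of $\theta$. Larger distances have probability at most
$C\theta_*^{1/4}$, by Theorem~\ref{T:tight} at scale $N$.
\end{proof}

The next lemma constructs a Cameron--Martin shift that rewards passage through a
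prescribed point. A superscript $k$ refers to the noise $\dot W+k$.

\begin{lemma}\label{L:funnel}
Given $K,L\ge1$ and $\theta>0$, there is a Cameron--Martin function $k\ge0$ with
$\int\sup_xk(r,x)\,\ud r\le L$ and the following property. On the event
$U([-1,1],0)\le K$, for all $x,y$,
\[
 \max\{\cl(x,y),\Lambda(x,y)-\theta\omega\}\le\cl^k(x,y)
 \le\max\{\cl(x,y),\Lambda(x,y)+\theta\omega\}.
\]
Here $\cl(x,y)=\cl(-1,x;1,y)$, $\omega=1+|x|^2+|y|^2$, and
\[
 \Lambda(x,y)=\cl(-1,x;0,0)+L+\cl(0,0;1,y).
\]
We may take $k$ supported in the time interval $[-1/2,0]$, or in $[0,1/2]$.
\end{lemma}

\begin{proof}
Take $k(r,x)=L\ep^{-2}\1_{[-\ep^2,0]}(r)\,\phi(x/\sqrt\ep)$ with $\ep$ small. Here
$0\le\phi\le1$ is a bump function equal to one near the origin. Geodesics from
$(-\ep^2,0)$ to $(0,0)$ stay within $CK\ep$ of the origin. So~\eqref{E:jensen} gives
$\cl^k(-\ep^2,0;0,0)\ge\cl(-\ep^2,0;0,0)+L$. The composition law and the H\"older bound
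then give the lower estimate.

If $\cl^k(x,y)>\cl(x,y)$, the second inequality of~\eqref{E:jensen} shows that some
point $v$ in the support of $k$ lies on a geodesic of $\cl^k$. Then
$\cl^k(x,y)\le\cl(-1,x;v)+L+\cl(v;1,y)$, which is at most
$\Lambda(x,y)+\theta\omega$ for small $\ep$. Time reversal gives the other choice of
support.
\end{proof}

A \emph{chain} on $[s,s+2n]$ is a sequence of points
$Y=(Y_s,Y_{s+2},\dots,Y_{s+2n})$. Its \emph{length} $|Y|$ is the sum of $\cl$ over its
steps, and its \emph{cost} is $F-G_s^-(Y_s)-|Y|-G^+_{s+2n}(Y_{s+2n})$. Write
$\cl_r(x,y)=\cl(r-1,x;r+1,y)$. Two chains have a \emph{$\theta$-contact} at the step
centered at $r$ if
\[
 \cl_r(Y_{r-1},Y_{r+1})+\cl_r(Y'_{r-1},Y'_{r+1})
 -\cl_r(Y_{r-1},Y'_{r+1})-\cl_r(Y'_{r-1},Y_{r+1})\le\theta .
\]
In words, their futures can be exchanged at that step for a total loss of at most
$\theta$.

\begin{lemma}\label{L:contact}
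Given $K_0,\theta,\ep>0$, there is $n_0$ such that, for $n_0\le n\le N/100$,
\[
 \Av\PP\big(\text{some chain on $[s,s+2n]$ of cost at most $K_0$ has no
 $\theta$-contact with $X$}\big)\le\ep .
\]
\end{lemma}

\begin{proof}
Fix $s$. For a step center $r$ and $z\in\Z^d$, let $\mathcal E(r,z)$ be the event that
\begin{itemize}
\item $U([r-1,r+1],z)\le K$, and
$G^\pm_{r\pm1}(x)\le G^\pm_{r\pm1}(z)+K+|x-z|^2/5$ for all $x$;
\item there are two chains of cost at most $K_0$, both within $K$ of $z$ at times
$r\pm1$, which have no $\theta$-contact at any step of $[s,s+2n]$.
\end{itemize}
Let $k=k_{r,z}$ be the shift of Lemma~\ref{L:funnel}, translated to $(r,z)$, with
parameters $K,L,\theta'$. We choose $K$ in Step~3.

\step{Step 1: Effect of the shift.}
On $\mathcal E(r,z)$, the two chains gain at least $L-C(K)$, and $F^k\le F+L$. So their
costs for $\cl^k$ are at most $K_1=K_0+C(K)$, and $F^k\ge F+L-K_1$.

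Consider any chain whose cost for $\cl^k$ is at most $K_1$. Let $x,y$ be its positions
at times $r\pm1$. Then
\[
 G^-_{r-1}(x)+\cl_r^k(x,y)+G^+_{r+1}(y)\ge F+L-2K_1 .
\]
If $L>2K_1$, this excludes $\cl_r^k(x,y)=\cl_r(x,y)$. Hence
$\cl_r^k(x,y)\le\Lambda+\theta'\omega$. The bounds on $G^\pm$ then force
$|x-z|,|y-z|\le R$, where $R$ depends only on $K$ and $K_1$.

Now take $L$ large and then $\theta'$ small. On this window $\cl_r^k$ is within
$\theta/4$ of $\Lambda$, which is a function of $x$ plus a function of $y$. So, for
$\cl^k$, any two chains of cost at most $K_1$ have a $\theta$-contact at $r$.

\step{Step 2: The shifted events are essentially disjoint.}
Let $\mathcal E^*(r,z)$ be the event that $\dot W-k_{r,z}$ satisfies $\mathcal E(r,z)$.
On $\mathcal E^*(r,z)$ there are two chains of cost at most $K_1$ with no contact at
any step other than $r$, because the other steps are not affected by $k_{r,z}$. On
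$\mathcal E^*(r',z')$, any two such chains have a contact at $r'$. So the two events
are disjoint when $r\ne r'$. When $r=r'$, they can occur together only if
$|z-z'|\le2R$.

Let $\zeta(r,z)$ be the centered Gaussian variable associated with $k_{r,z}$, so that
$\PP(\mathcal E^*)=\E[\1_{\mathcal E}\,e^{-\zeta-\Var\zeta/2}]$. For every $K_2$ we
obtain
\begin{equation}\label{E:count}
 \sum_{r,z}\PP\big(\mathcal E(r,z),\ \zeta(r,z)\le K_2\big)\le C_1,
\end{equation}
where $C_1$ does not depend on $n$.

\step{Step 3: Conclusion.}
Call $r$ good if, with $z=\fl{X_r}$, the first condition of $\mathcal E(r,z)$ holds,
$\zeta(r,z)\le K_2$, and all points with $\Psi_{r\pm1}\le K_0$ lie within $K$ of $z$.
By Lemmas~\ref{L:tame} and~\ref{L:ties}, we can choose $K$ and then $K_2$ so that the
average probability of not being good is at most $\ep/2$. On the event in the
statement, $\mathcal E(r,\fl{X_r})$ occurs for every good $r$. By~\eqref{E:count}, $n$
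times its average probability is at most $C_1+\ep n/2$.
\end{proof}

\subsection{Predicting the path}
We return to positive temperature. Fix a scale $\rho>0$, write $\ca=\ca_\rho$, and let
$\eta'$ be an independent copy of $\eta$. Let $\tilde\eta^s$ be equal to $\eta'$ at
all scales below $\rho$ and on the whole slab $[s-2,s+2]$, and equal to $\eta$
elsewhere. We write $\Ent$ for the Shannon entropy.

\begin{proposition}\label{P:predict}
For every $\ep>0$ there are $\delta_0,C_\ep>0$ with the following property. Let
$N\ge100$, and let $\nu$ be small enough, depending on $\ep$ and $N$ but not on
$\rho$. If
\begin{equation}\label{E:stable}
 \E\Var\big(\cl^\nu(0,0;t,0)\mid\ca\big)\le\delta_0^2\,t^{2\chi}
 \qquad\text{for }4\le t\le N,
\end{equation}
then $\Av\Ent(\fl{X_s}\mid\tilde\eta^s)\le\ep\log N+C_\ep$.
\end{proposition}

\begin{proof}
\step{Step 1: A multiscale description of the path.}
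We will choose an integer $M$, a multiple $n$ of $2M$, and an integer $u_0\ge2$, all
independent of $N$. Let $u_j=u_0M^j$, for those $j\ge0$ with $nu_j\le N/100$. If there
is no such $j$, the claim follows by enlarging $C_\ep$. Define
\[
 A_j=\big(\fl{u_j^{-\xi}X_{s-nu_j}},\ \fl{u_j^{-\xi}X_{s+nu_j}}\big).
\]
A $\Z^k$-valued variable $V$ satisfies $\Ent V\le C_k(1+\E\log(1+|V|))$. So the
coarsest $A_j$ has bounded entropy. By Corollary~\ref{C:animal}, so does $\fl{X_s}$
given $A_0$, on average over $s$. By the chain rule it suffices to prove
\begin{equation}\label{E:onestep}
 \Av\Ent(A_{j-1}\mid A_j,\tilde\eta^s)\le C_*
\end{equation}
with $C_*$ independent of $M$. We then choose $M$ so that $C_*/\log M\le\ep$.

Work at scale $u_j$, and write $A_j=(A^-,A^+)$. Given $A_j$ and $\tilde\eta^s$, sample
a polymer $Y$ from $(s-n,A^-)$ to $(s+n,A^+)$ in the environment $\tilde\eta^s$. Put
$D=\max_\pm|Y_{s\pm n/M}-X_{s\pm n/M}|$. The left side of~\eqref{E:onestep} is at most
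$C+C\Av\E\log(1+M^\xi D)$. So it is enough to show that
\begin{equation}\label{E:twobounds}
 \Av\E\log(1+D)\le C\qquad\text{and}\qquad\Av\PP(D>3M^{-\xi})\le1/\log M .
\end{equation}
The second moments of $D$ are bounded uniformly in $\nu$. We may therefore argue along
an arbitrary sequence $\nu\to0$ satisfying~\eqref{E:stable}, and work in the limit of
Section~\ref{S:geometry}. Let $\tilde\cl$ be the limiting field of $\tilde\eta^s$.

\step{Step 2: The path $Y$ is almost a geodesic of $\cl$.}
Let $\theta\in(0,1)$. Let $\mathcal G$ be the event that $Y$, viewed as a chain on
$[s-n,s+n]$, satisfies $|Y|\ge\cl(s-n,A^-;s+n,A^+)-\theta$. We claim that, for fixed
$n$ and $\theta$, $\Av\PP(\mathcal G^c)$ is arbitrarily small if $\delta_0$ is small
and $u_0$ is large.

Apply Lemma~\ref{L:tame} at scale $nu_j$. It shows that $Y$ stays in a bounded window
around $X_s$, with average probability close to one. It also gives
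$\Av\E\log^2(1+D)\le C\log^2n$.

Next consider a deterministic window and a pair of times of the chain. Resampling the
small scales changes each value of $\cl$ by $O(\delta_0n^\chi)$ in $L^2$,
by~\eqref{E:stable} and~\ref{P:shear}. Resampling the slab, whose length is $4/u_j$ in
the present units, has an effect that vanishes as $u_0\to\infty$, by
Theorem~\ref{T:tight}. By equicontinuity, $|\tilde\cl-\cl|\le\theta/(10n)$ on the whole
window and for all such pairs of times, with probability close to one.
By~\eqref{E:transfer} at scale $nu_j$, the same holds on average for the window around
$X_s$. Since $Y$ is a geodesic of $\tilde\cl$, the claim follows.

We also need a bound on the cost of $Y$. Compare it with the path that leaves $A^-$,
joins $X$ after ten time units, and leaves $X$ ten units before reaching $A^+$. On
$\mathcal G$, this and~\eqref{E:profile} give
\begin{equation}\label{E:cost}
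 \operatorname{cost}(Y)\le C(K_{s-n}^2+K_{s+n}^2).
\end{equation}

\step{Step 3: The first bound in~\eqref{E:twobounds}.}
By~\eqref{E:cost} and Lemmas~\ref{L:tame} and~\ref{L:ties}, with
$\tau=w^{\chi/(2\xi)}$, we have
\[
 \Av\PP(\mathcal G,\ D\ge w)\le Cw^{-c}\qquad\text{for }3\le w\le(N/u_j)^\xi .
\]
Larger values of $w$ contribute $O(1)$ to the logarithmic moment, because $X$ and $Y$
are of order $(N/u_j)^\xi$. The event $\mathcal G^c$ contributes at most
$C(\log n)(\Av\PP(\mathcal G^c))^{1/2}$, which is at most one by Step~2. The resulting
constant does not depend on $M$, $n$ or $\theta$.

\step{Step 4: The second bound in~\eqref{E:twobounds}.}
Choose $K_0$ so that the right side of~\eqref{E:cost} exceeds $K_0$ with average
probability at most $1/(5\log M)$. By Lemma~\ref{L:ties}, choose $\theta$ so that,
outside an event of the same average probability, all points with
$\Psi_{s\pm n/M}\le3\theta$ lie within $3M^{-\xi}$ of $X_{s\pm n/M}$. By
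Lemma~\ref{L:contact}, choose $n$ so that, again with the same exceptional
probability, every chain of cost at most $K_0$ has a $\theta$-contact with $X$ in each
of $[s-n,s-n/M]$ and $[s+n/M,s+n]$. Finally choose $\delta_0$ and $u_0$ by Step~2.

Outside the exceptional events, exchange $X$ and $Y$ between their two contacts. This
produces a chain $Y'$ with the endpoints of $Y$, and a chain $X'$ with the endpoints of
$X$. They satisfy $|X'|+|Y'|\ge|X|+|Y|-2\theta$. On $\mathcal G$ we have
$|Y'|\le|Y|+\theta$, so $X'$ has cost at most $3\theta$. It passes through
$Y_{s\pm n/M}$, and therefore $D\le3M^{-\xi}$.
\end{proof}

\subsection{Amplification along a predictable path}
In the next statement the polymer may be pinned at $(N,0)$ or have a free end, and $F$
is its renormalized free energy at temperature $\nu$.

\begin{proposition}\label{P:amplify}
For $\delta,\ep>0$ there is $c>0$ with the following property. Let $100\le N\le N_1$,
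and let $\nu$ be small enough, depending on $\delta,\ep,N_1$ but not on $\rho$. Assume
\[
 \E\Var\big(\cl^\nu(0,0;2,0)\mid\ca\big)\ge\delta^2 .
\]
Let $\mathcal S_s\subset\Z^d$ be sets of at most $m$ points, determined by
$\tilde\eta^s$ and independent randomness, such that
$\Av\PP(\fl{X_s}\in\mathcal S_s)\ge2\ep$. Then
\[
 \E\Var(F\mid\ca)\ge cN/m^2 .
\]
\end{proposition}

\begin{proof}
Let $J=[s-1,s+1]$ and $Y_z=\cl^\nu(s-1,z;s+1,z)$. Let $\phi$ be the truncation at
levels $\pm b$. By the moment bounds of Theorem~\ref{T:tight}, we can choose $b\ge1$,
depending only on $\delta$, so that $\E\Var(\phi(Y_z)\mid\ca)\ge\delta^2/2$. Fix
$\theta>0$ such that $10b^2\theta\le\delta^2/4$.

\step{Step 1: Forcing the path through two points.}
Let $k=k_{s,z}$ be the sum of two shifts from Lemma~\ref{L:funnel}, with reward $L$,
centered at $(s-1,z)$ and $(s+1,z)$ and supported outside the interior of $J$. Put
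\[
 B_z=G^-_{s-1}(z)+G^+_{s+1}(z)+2L ,
\]
which does not depend on the noise in $J$. Let $\mathcal D(s,z)$ be the event
\[
 \PP\big(|F^k-B_z-Y_z|>\theta\ \big|\ \eta\text{ outside }[s-2,s+2]\big)\le\theta .
\]
We claim that the shifts can be chosen, independently of $N$, so that
\begin{equation}\label{E:D}
 \Av\PP\big(\mathcal D(s,\fl{X_s})\big)\ge1-\ep\qquad\text{for small }\nu .
\end{equation}

Let hats refer to the noise in which $[s-2,s+2]$ is replaced by a fresh copy, and let
$z=\fl{X_s}$. By Markov's inequality, it suffices to show that
$|\hat F^k-\hat B_z-\hat Y_z|\le\theta/2$ with average probability at least
$1-\ep\theta/2$, in any limit $\nu\to0$.

For large $K$, Lemma~\ref{L:tame} shows that $K_s\le K$ and
$\hat U([s-2,s+2],z)\le K$ with average probability close to one. On this event,
\[
 \hat F\ge\hat B_z-2L+\hat Y_z\ge F-CK^2 .
\]
Since $(F,\hat F)$ is exchangeable, we also have $\hat F\le F+CK^2$ with average
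probability close to one. Now apply Lemma~\ref{L:funnel} on $[s-2,s]$ and on
$[s,s+2]$. By~\eqref{E:profile}, each term that uses a reward is maximized within
distance $C(K,L)$ of $z$, so its error can be made arbitrarily small. The term that
uses both rewards equals $\hat B_z+\hat Y_z$. The other terms are at most $\hat F+L$,
and so they are smaller once $L>2CK^2+1$. This proves~\eqref{E:D}.

\step{Step 2: A test function for each time.}
Choose $z_s$ uniformly in $\mathcal S_s$, which we may assume nonempty. It is
independent of the noise in $[s-2,s+2]$ and of all scales of $\eta$ below $\rho$.
By~\eqref{E:D},
\begin{equation}\label{E:guess}
 \Av\PP(\mathcal D(s,z_s))\ge\ep/m .
\end{equation}
Write $z=z_s$, let $\mathcal R_s$ be the Cameron--Martin density of the shift
$k_{s,z}$, and set
\[
 \Theta_s=\mathcal R_s\big(\phi(Y_z)-\E[\phi(Y_{z'})\mid\ca]\big|_{z'=z}\big).
\]
Then $\|\Theta_s\|_2\le C(\delta,\ep)$. Let $\E_J$ and $\Cov_J$ refer to integration
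over the scales below $\rho$ in $J$, with everything else frozen. The shift does not
act on $J$, so $\E_J\Theta_s=0$ and
\[
 \E[F\Theta_s]=\E\Cov_J\big(F^k,\phi(Y_z)\big).
\]
Property~\ref{P:fkg} shows that this covariance is nonnegative. The function
$F^k-\phi(F^k-B_z)$ is also nondecreasing in the noise of $J$. Hence
\begin{align*}
 \Cov_J\big(F^k,\phi(Y_z)\big)&\ge\Cov_J\big(\phi(F^k-B_z),\phi(Y_z)\big)\\
 &\ge\Cov_J\big(\phi(Y_z),\phi(Y_z)\big)-2b\,\E_J|\phi(F^k-B_z)-\phi(Y_z)| .
\end{align*}
Use this bound on $\mathcal D(s,z_s)$ and nonnegativity elsewhere. Integrating over the
noise in $[s-2,s+2]$ gives
\begin{equation}\label{E:corr}
 \E[F\Theta_s]\ge\tfrac14\delta^2\,\PP(\mathcal D(s,z_s)).
\end{equation}

\step{Step 3: Conclusion.}
If $|s-s'|\ge4$, then $\Theta_{s'}$ does not depend on the scales below $\rho$ in $J$.
So along each arithmetic progression of step $4$, the variables $\Theta_s$ are
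orthogonal to one another and to $L^2(\ca)$. Bessel's inequality, together
with~\eqref{E:corr} and~\eqref{E:guess}, gives
\[
 \E\Var(F\mid\ca)\ge c\sum_s\E[F\Theta_s]^2\ge cN/m^2 .\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We assume Condition~\ref{C:tight} in Steps 1--5. The upper bound in (ii) follows from
Theorem~\ref{T:tight}. Set
\[
 \delta_R(T)^2=T^{-2\chi}\,\E\Var\big(\Phi(0,0;T,0)\mid\ca_R\big).
\]

\step{Step 1: The initial scale.}
We claim that $\delta_R(R^{1/\xi})\ge c_1>0$ for all $R\ge1$. After scaling, we must
bound $\E\Var(\cl^\nu(0,0;1,0)\mid\ca_1)$ from below, uniformly in $\nu\le1$. Let
$\Theta$ be the integral of $\eta$ over $[0,1]\times\{|z|\le K\}\times[1/2,1]$, which
is independent of $\ca_1$. Gaussian integration by parts gives
\[
 \E\big[\cl^\nu(0,0;1,0)\,\Theta\big]\ge c\int_0^1\PP(|X_r|\le K-1)\,\ud r .
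\]
For large $K$ the right side is bounded below, by tightness of the paths. This proves
the claim.

\step{Step 2: Sensitivity recurs.}
Take $\ep=(1-2\chi)/8$ in Proposition~\ref{P:predict}, and decrease $\delta_0$ so that
$\delta_0\le c_1$. We claim that there are $N_0$ and $T_0$ such that, for every $R$ and
every $T\ge T_0$,
\begin{equation}\label{E:recur}
 \delta_R(T)\ge\delta_0\quad\Longrightarrow\quad
 \delta_R(T')\ge\delta_0\ \text{ for some }T'\in[2T,N_0T/2].
\end{equation}
Suppose that this fails, and take $T/2$ as the unit of time. Then $\nu=(T/2)^{-\chi}$
is small, and~\eqref{E:stable} holds with $N=N_0$. Let $H=\ep\log N_0+C_\ep$. Let
$\mathcal S_s$ consist of the values of $\fl{X_s}$ whose conditional probability given
$\tilde\eta^s$ is at least $e^{-2H}$. It has at most $e^{2H}$ points. By
Proposition~\ref{P:predict} and Markov's inequality, it contains $\fl{X_s}$ with
average probability at least $1/2$. Proposition~\ref{P:amplify} now gives
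\[
 cN_0^{1-4\ep}\le\Var F\le CN_0^{2\chi},
\]
with $c$ and $C$ independent of $N_0$. This is false for large $N_0$, which
proves~\eqref{E:recur}.

\step{Step 3: Proof of \emph{(ii)}.}
Let $R$ be large. By Steps 1 and 2, every $T'\ge100R^{1/\xi}$ can be written as
$T'=NT/2$, where $T\ge R^{1/\xi}$, $\delta_R(T)\ge\delta_0$ and
$100\le N\le100N_0$. Take $T/2$ as the unit of time. Apply
Proposition~\ref{P:amplify} with $\mathcal S_s$ a deterministic ball, whose radius
depends only on $N_0$. This proves (ii) for both end conditions.

\step{Step 4: Proof of \emph{(iii)}.}
Let $\rho=R_0\nu^{\xi/\chi}$, which tends to zero. By (ii) and scaling, every bounded
continuous function $g$ of finitely many smooth averages of the noise satisfies
\[
 \E\big(\cl^\nu(0,0;1,0)-g(W^{>\rho})\big)^2\ge c .
\]
Since $g(W^{>\rho})\to g(W)$ in $L^2$, we obtain $\E(F-g(W))^2\ge c$. Such functions
are dense in $L^2(\sigma(W))$, so $\E\Var(F\mid W)\ge c$. The computation of Step~1,
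with $\Theta$ replaced by $W(\psi)$ for a smooth $\psi\ge0$, shows that $F$ has
covariance bounded below with a fixed linear functional of $W$. This gives the second
inequality.

By time reversal, (ii) also gives $\E\Var(h^\nu(1,y)\mid\ca_\rho)\ge c$. By
Lemma~\ref{L:tube} and Theorem~\ref{T:tight}, the centered variable $h^\nu(1,y)$ is
approximated in $L^2$, uniformly in $\nu$, by a function of the weights of paths
staying within some distance $K$ of $y$. For $|y|>2K+2$, these approximations at $y$
and at $0$ are conditionally independent given $\ca_\rho$. So the increment has
expected conditional variance at least $c$, and we pass to the limit as before.

\step{Step 5: Proof of \emph{(iv)}.}
We treat $s\in[1/4,3/4]$. Any other compact subinterval of $(0,1)$ only changes the
constants. If (iv) fails there, some measurable function $g$ satisfies
$\int_{1/4}^{3/4}\PP(X_s=g(s,W))\,\ud s>0$.

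Approximate $g$ by continuous functions of $W^{>\rho}$, with $\rho$ as in Step~4, and
rescale the time interval to $[0,N]$. Let $X'$ be a polymer in the noise whose scales
below $\rho$ are taken from $\eta'$. It is conditionally independent of $X$ given
$\ca$. By the Cauchy--Schwarz inequality, there is $\ep>0$, independent of $N$, such
that
\[
 \Av\PP(|X_s-X'_s|\le1)\ge3\ep
\]
on a suitably shifted grid, for all small $\nu$ in our subsequence.

Let $\tilde X$ be a polymer in $\tilde\eta^s$. This environment differs from that of
$X'$ only on $[s-2,s+2]$. As in Step~1 of Proposition~\ref{P:amplify}, the cost of
$\tilde X_s$ in the environment of $X'$ is bounded, with average probability close to
one. By Lemma~\ref{L:ties}, there is $K$ independent of $N$ such that
$\Av\PP(|\tilde X_s-X_s'|>K)\le\ep$ for small $\nu$.

Apply Proposition~\ref{P:amplify} with $\mathcal S_s$ the set of lattice points within
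$K+1+\sqrt d$ of $\tilde X_s$. Its first hypothesis holds by (ii). We obtain
$cN\le CN^{2\chi}$ for all large $N$, a contradiction.

\step{Step 6: Proof of \emph{(i)}.}
Suppose that $\Phi^\nu(0,0;1,0)-c_\nu$ converges in probability. Then
Condition~\ref{C:tight} holds, by~\eqref{E:scaling} and Lemma~\ref{L:local}. In any
subsequential limit, $\cl(0,0;1,0)$ differs by a constant from the limit in
probability, and is therefore a function of $W$. This contradicts (iii).
\end{proof}

\appendix

\section{A lattice animal estimate}

The following is a variant of the bounds for greedy lattice animals in~\cite{CGGK}. It
requires independence only in time.

\begin{lemma}\label{L:animal}
Let $\zeta_i=(\zeta_i(z,z'))_{z,z'\in\Z^d}$, $1\le i\le M$, be independent nonnegative
arrays with $\|\zeta_i(z,z')\|_q\le1$, where $q=12d+6$. For every $\theta>0$,
\[
 \E\sup_{z_0=0,\,z_1,\dots,z_M}\sum_{i=1}^M
 \big(\zeta_i(z_{i-1},z_i)-\theta|z_i-z_{i-1}|^2\big)\le C_\theta M .
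\]
\end{lemma}

\begin{proof}
Let $Q=\sum_i|z_i-z_{i-1}|^2$. For $\lambda=2^l\ge1$, let $N_\lambda$ count the steps
with $\zeta_i>\lambda$. Group the indices into consecutive blocks of length
$n=\lambda^3$. A block in which the sequence moves farther than $n^2$ from its starting
point contributes at least $n^3$ to $Q$. Such blocks therefore contain at most $Q/n^2$
indices.

For a block $g$ and $v\in\Z^d$, let $V_g(v)$ count the indices $i\in g$ such that
$\zeta_i(z,z')>\lambda$ for some $z,z'$ within $(1+\sqrt d)n^2$ of $n^2v$. Each index is
counted with probability at most $Cn^{4d}\lambda^{-q}=C\lambda^{-6}$, independently of
the others. Hence $\E e^{V_g(v)}\le C$.

Let $v_g=\fl{z/n^2}$, where $z$ is the starting point of block $g$. If $n\le M$, then
$\sum_g|v_g-v_{g-1}|\le CM/n+Q/n^2$. Summing exponential moments over all sequences
$(v_g)$ starting at $0$ gives
\[
 \E\sup_{(v_g)}\Big(\sum_gV_g(v_g)-\sum_g|v_g-v_{g-1}|\Big)\le CM/n .
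\]
If $n>M$, there is one block, and $\E V_1(0)\le CM\lambda^{-6}$. In both cases
$N_\lambda\le\Xi_\lambda+2Q\lambda^{-6}$ for all sequences, where
$\E\Xi_\lambda\le CM\lambda^{-3}$. Finally
$\sum_i\zeta_i\le\lambda_0M+\sum_{\lambda\ge\lambda_0}2\lambda N_\lambda$, and we choose
$\lambda_0$ large in terms of $\theta$.
\end{proof}

\begin{corollary}\label{C:animal}
Consider a polymer as in~\eqref{E:compose}, with $\sigma\ge1$ and $M$ pieces of lengths
in $[1,20]$. It starts at $0$, and its end is either free or pinned at $0$. Assume that
the kernels are independent and that their suprema over unit boxes have bounded
$L^q$ norms. Write $X_i=X_{t_i}$. Then
\[
 \E\sum_i|X_i-X_{i-1}|^2\le CM,\qquad
 \E\sum_i\zeta_i(\fl{X_{i-1}},\fl{X_i})\le CM\sup_{i,z,z'}\|\zeta_i(z,z')\|_q ,
\]
for any nonnegative arrays $\zeta_i$ that are independent over $i$. These arrays may
depend on the noise.
\end{corollary}

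\begin{proof}
Jensen's inequality, used twice, gives
\[
 \tfrac14\langle\ck\rangle\le\sigma^{-1}\log\langle e^{\sigma\ck/4}\rangle
 \le\sup_X\Big(\sum_iY_i-\tfrac14\ck\Big)+\sigma^{-1}\log\bE e^{\sigma\ck/2}
 -\bE\sum_iY_i .
\]
Each term has mean at most $CM$, the first by Lemma~\ref{L:animal}. This proves the
first bound. The second follows from the first and Lemma~\ref{L:animal}, by
homogeneity.
\end{proof}

\section{An inequality on product spaces}

Let $g=\sum_Sg_S$ be the Hoeffding decomposition of a bounded function of independent
coordinates $\omega_i$, and let $g^{\le m}=\sum_{|S|\le m}g_S$. We use Bourgain's square
function inequality~\cite{Bou}:
\[
 \|g^{\le m}\|_4^4\le C_m\,\E\Big(\sum_{|S|\le m}g_S^2\Big)^2 .
\]
The next lemma is a simple form of global hypercontractivity~\cite{KLLM}.

\begin{lemma}\label{L:degree}
If $\E[g^2\mid\omega_I]\le\delta$ for all $|I|\le m$, then
$\|g^{\le m}\|_2^2\le C_m\delta^{1/3}\,\E|g|^{4/3}$.
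\end{lemma}

\begin{proof}
Given $\omega_I$, the terms $g_S$ with $S\supset I$ are orthogonal, and their sum is
$\prod_{i\in I}(1-\E_i)g$. Hence
$\sum_{S\supset I}\E[g_S^2\mid\omega_I]\le4^m\delta$ for $|I|\le m$. If $S\cap S'=I$,
then $g_S$ and $g_{S'}$ are conditionally independent given $\omega_I$. Writing
$u=g^{\le m}$, we get
\[
 \|u\|_4^4\le C_m4^m\delta\sum_I\ \sum_{S\supset I,\,|S|\le m}\|g_S\|_2^2
 \le C_m8^m\delta\,\|u\|_2^2 .
\]
Combine this with $\|u\|_2^2=\E[ug]\le\|u\|_4\|g\|_{4/3}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKQ} T.~Alberts, K.~Khanin and J.~Quastel, \emph{The continuum directed random
polymer}, J. Stat. Phys. \textbf{154} (2014).

\bibitem{AZ} K.~Alexander and N.~Zygouras, \emph{Subgaussian concentration and rates of
convergence in directed polymers}, Electron. J. Probab. \textbf{18} (2013).

\bibitem{BL} Y.~Bakhtin and L.~Li, \emph{Zero temperature limit for directed polymers
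and inviscid limit for stationary solutions of stochastic Burgers equation}, J. Stat.
Phys. \textbf{172} (2018).

\bibitem{BMEG} D.~Bandak, A.~Mailybaev, G.~Eyink and N.~Goldenfeld, \emph{Spontaneous
stochasticity amplifies even thermal noise to the largest scales of turbulence in a few
eddy turnover times}, Phys. Rev. Lett. \textbf{132} (2024).

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly, \emph{Rotationally invariant first
passage percolation: breaking the $n/\log n$ variance barrier}, arXiv:2604.01214.

\bibitem{BAK} G.~Ben Arous and P.~Kivimae, \emph{Wandering exponents and the free energy
of the high-dimensional elastic polymer}, arXiv:2605.05631.

\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm, \emph{First passage percolation has
sublinear distance variance}, Ann. Probab. \textbf{31} (2003).

\bibitem{vdBK} J.~van den Berg and H.~Kesten, \emph{Inequalities for the time constant
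in first-passage percolation}, Ann. Appl. Probab. \textbf{3} (1993).

\bibitem{BGK} D.~Bernard, K.~Gaw\k{e}dzki and A.~Kupiainen, \emph{Slow modes in passive
advection}, J. Stat. Phys. \textbf{90} (1998).

\bibitem{Bou} J.~Bourgain, \emph{Walsh subspaces of $L^p$-product spaces}, S\'eminaire
d'Analyse Fonctionnelle, \'Ecole Polytechnique (1979--1980). See also his appendix to
E.~Friedgut, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem{CRW} J.~Cao, G.~Rang and J.~Wu, \emph{Disorder thresholds and free energy of
Brownian directed polymers with product and radial spatial correlations},
arXiv:2608.29501.

\bibitem{COTX} L.~Chen, C.~Ouyang, S.~Tindel and P.~Xia, \emph{A class of
$d$-dimensional directed polymers in a Gaussian environment}, arXiv:2603.06574.

\bibitem{CGGK} J.~T.~Cox, A.~Gandolfi, P.~Griffin and H.~Kesten, \emph{Greedy lattice
animals I: upper bounds}, Ann. Appl. Probab. \textbf{3} (1993).

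\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled, \emph{Coalescence of geodesics and the
BKS midpoint problem in planar first-passage percolation}, Geom. Funct. Anal.
\textbf{34} (2024).

\bibitem{ED} G.~Eyink and T.~Drivas, \emph{Spontaneous stochasticity and anomalous
dissipation for Burgers equation}, J. Stat. Phys. \textbf{158} (2015).

\bibitem{GGH} S.~Ganguly, V.~Ginsburg and Z.~Himwich, \emph{Temperature chaos in
directed polymers}, arXiv:2607.18194.

\bibitem{GIKP} D.~Gomes, R.~Iturriaga, K.~Khanin and P.~Padilla, \emph{Viscosity limit
of stationary distributions for the random forced Burgers equation}, Mosc. Math. J.
\textbf{5} (2005).

\bibitem{GM} E.~Gwynne and J.~Miller, \emph{Existence and uniqueness of the Liouville
quantum gravity metric for $\gamma\in(0,2)$}, Invent. Math. \textbf{223} (2021).

\bibitem{HP} Z.~Himwich and S.~Parekh, \emph{The directed landscape is a black noise},
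arXiv:2404.16801.

\bibitem{JTF} H.~K.~Janssen, U.~C.~T\"auber and E.~Frey, \emph{Exact results for the
Kardar--Parisi--Zhang equation with spatially correlated noise}, Eur. Phys. J. B
\textbf{9} (1999).

\bibitem{KLLM} P.~Keevash, N.~Lifshitz, E.~Long and D.~Minzer, \emph{Hypercontractivity
for global functions and sharp thresholds}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem{Lac} H.~Lacoin, \emph{Influence of spatial correlation for directed polymers},
Ann. Probab. \textbf{39} (2011).

\bibitem{LJR} Y.~Le Jan and O.~Raimond, \emph{Integration of Brownian vector fields},
Ann. Probab. \textbf{30} (2002).

\bibitem{MR} A.~Mailybaev and A.~Raibekas, \emph{Spontaneously stochastic Arnold's cat},
Arnold Math. J. \textbf{9} (2023).

\bibitem{MHKZ} E.~Medina, T.~Hwa, M.~Kardar and Y.-C.~Zhang, \emph{Burgers equation with
correlated noise: renormalization-group analysis and applications to directed polymers
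and interface growth}, Phys. Rev. A \textbf{39} (1989).

\bibitem{MF} G.~Moreno Flores, \emph{On the (strict) positivity of solutions of the
stochastic heat equation}, Ann. Probab. \textbf{42} (2014).

\bibitem{Pitt} L.~Pitt, \emph{Positively correlated normal variables are associated},
Ann. Probab. \textbf{10} (1982).

\bibitem{Tsi} B.~Tsirelson, \emph{Nonclassical stochastic flows and continuous
products}, Probab. Surv. \textbf{1} (2004).

\end{thebibliography}

\end{document}
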